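\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bu}{\beta_{\mathrm u}}
\newcommand{\bp}{\beta_{\mathrm p}}
\newcommand{\U}{\Upsilon}

\begin{document}
\title{The exact regularity of SLE curves in $\kappa$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One Brownian path $B$ produces all the curves SLE$_\kappa$, through the driving functions $\sqrt\kappa B$. We show that for $\kappa<4$ the curve is a $C^\beta$ function of $\kappa$, in the uniform norm, for every $\beta$ below an explicit finite exponent and for no $\beta$ above it. In particular it is continuously differentiable in $\kappa$ up to $\kappa\approx2.46$, and on no interval beyond. We also find the exact order of its Taylor expansion at a fixed $\kappa$. H\"older continuity for $\kappa<8/3$ was proved in \cite{FTY}.
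\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

A continuous real function $\lambda$ determines conformal maps $g_t$ onto the upper half-plane $\HH$ by the Loewner equation
$$\partial_tg_t(z)=\frac2{g_t(z)-\lambda(t)},\qquad g_0(z)=z.$$
It generates the curve $\gamma$ if the domain of $g_t$ is the unbounded component of $\HH\setminus\gamma[0,t]$ for every $t$. The map $\lambda\mapsto\gamma$ behaves well on regular driving functions. The curve gains half a derivative \cite{W,LT}, and if $\lambda$ has small H\"older-$1/2$ norm, the curve of $c\lambda$ is analytic in $c$ \cite{T}. The driving function of greatest interest, Brownian motion, is too rough for these results.

Let $B$ be a standard Brownian motion and let $\gamma^\kappa$ be the SLE$_\kappa$ curve generated by $\sqrt\kappa B$. We ask how regular $\gamma^\kappa$ is as a function of $\kappa$. Johansson Viklund, Rohde and Wong \cite{JRW} proved that almost surely the curves exist simultaneously, and are H\"older continuous in $\kappa$, for $\kappa<8(2-\sqrt3)$. Friz, Tran and Yuan \cite{FTY} extended this to $\kappa<8/3$. We determine the exact regularity for all $\kappa<4$. Put
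$$\bu(\kappa)=\frac{8/\kappa-2}{1+\kappa/8}+1-s_+(\kappa),\qquad
s_+(\kappa)=\frac{4\kappa+2\sqrt{2\kappa(2+\kappa)(8+\kappa)}}{(4+\kappa)^2}.$$
On $(0,4)$ the function $\bu$ decreases from $\infty$ to $0$.

\begin{theorem}\label{t:uniform}
Almost surely, $\sqrt\kappa B$ generates a curve $\gamma^\kappa$ for every $\kappa\in(0,4)$, and the following holds whenever $0<\kappa_0<\kappa_1<4$. The map
$$[\kappa_0,\kappa_1]\to C[0,1],\qquad\kappa\mapsto\gamma^\kappa,$$
is of class $C^\beta$ if $\beta<\bu(\kappa_1)$, and is not of class $C^\beta$ if $\beta>\bu(\kappa_1)$.
\end{theorem}

Thus SLE has arbitrarily many derivatives in $\kappa$ when $\kappa$ is small enough, but is infinitely differentiable on no interval. At a value of $\kappa$ chosen in advance the regularity is higher, and still finite. Put
$$\bp(\kappa)=\frac{8/\kappa-1}{1+\kappa/8}.$$

\begin{theorem}\label{t:pointwise}
Fix $\kappa_0\in(0,4)$. Almost surely, for each $\beta<\bp(\kappa_0)$ there is a polynomial $P$ with coefficients in $C[0,1]$ such that
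$$\|\gamma^\kappa-P(\kappa)\|_\infty=O(|\kappa-\kappa_0|^\beta)\quad\text{as }\kappa\to\kappa_0,$$
and for $\beta>\bp(\kappa_0)$ there is no such polynomial.
\end{theorem}

In both theorems the loss of smoothness comes from exceptional times.

\begin{theorem}\label{t:times}
(i) For each fixed $t$, the function $\kappa\mapsto\gamma^\kappa(t)$ is almost surely in $C^\infty(0,4)$.

(ii) Almost surely, there is a dense $G_\delta$ set of times $t\in[0,1]$ for which $\kappa\mapsto\gamma^\kappa(t)$ is not in $C^\beta[\kappa_0,\kappa_1]$ for any $0<\kappa_0<\kappa_1<4$ and $\beta>\bu(\kappa_1)$.
\end{theorem}

By scaling, $[0,1]$ may be replaced by any interval $[0,T]$. We make no claim at the critical exponents, or for $\kappa\ge4$.

The two terms of $\bu$ have a geometric meaning. The curve consists of about $r^{-1-\kappa/8}$ pieces of diameter $r$. In conformal coordinates, a piece comes within relative distance $\theta$ of its predecessor with probability about $\theta^{8/\kappa-2}$. So this happens somewhere when $r^{1+\kappa/8}=\theta^{8/\kappa-2}$. As $\kappa$ varies, the point of near contact slides along the earlier piece and inherits its roughness. Now $1-s_+$ is the optimal H\"older exponent of the conformal map onto one side of SLE \cite[Corollary 1.8]{GMS}. Hence this point can slide by $r\theta^{1-s_+}=\theta^{\bu}$ while $\kappa$ changes by $\theta$.

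Our main tool is the backward equation used in \cite{LT}, with a complex value of $\kappa$. We show that a solution is holomorphic in $\kappa$ on a disc whose radius is roughly the smallest angle that the solution makes with the real axis. Smoothness then follows from a joint estimate of this angle and the derivative of the flow. A union bound over $\kappa$ would lose a power in this estimate. We avoid the loss by showing that near contacts are essentially monotone in $\kappa$, and by using a two-point martingale. For sharpness we construct the sliding points.

Section \ref{s:prelim} contains notation and two deterministic lemmas. Section \ref{s:properties} gives probabilistic estimates for the backward flow. The positive halves of the theorems are proved in Section \ref{s:smooth} and the negative halves in Section \ref{s:sharp}. Section \ref{s:examples} lists some special values.

\medskip
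\noindent{\bf Remark.} Several ingredients come from earlier work. The dyadic decomposition is that of \cite{RS,JRW}. The one-point martingales are from \cite{RS,La}, and the two-point martingale is a backward version of those in \cite{SW}. Complex parameters were used in \cite{T}, and the monotonicity of Bessel flows in $\kappa$ in \cite{BMS}. The negative halves rely on theorems of Beffara \cite{Be}, Gwynne, Miller and Sun \cite{GMS}, and Schramm and Zhou \cite{SZ}, which are stated below.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

It suffices to consider noninteger $\beta$. Then $C^\beta$ means that the derivative of order $\lfloor\beta\rfloor$ is H\"older with exponent $\beta-\lfloor\beta\rfloor$. We use the variables
$$a=\frac2\kappa>\frac12,\qquad d=1+\frac1{4a},\qquad q=4a-1>1,\qquad\eta^a=\frac{\gamma^\kappa}{\sqrt\kappa}.$$
Then $\bu=(q-1)/d+1-s_+$ and $\bp=q/d$, and $\eta^a$ is the curve of the equation $\partial_tg_t=a/(g_t-B_t)$. This analytic change of variables does not affect the theorems.

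Throughout, $a_0>1/2$ is fixed, $\e>0$ is small, and $J\subset(1/2,\infty)$ is a compact interval centered at $a_0$ of length at most $\e$. Constants $c,C>0$ may change from line to line. Those in exponents do not depend on $\e$. Multiplicative constants may depend on $\e$ and, in pathwise estimates, on $B$. A dyadic number is an integer power of $2$.

\subsection{Loewner equation}

Let $f^a_t(z)=g_t^{-1}(z+B_t)$. Then $f_t^a(z)=Z_t$, where $Z_u=Z_u(a,t,z)=X_u+iY_u$ solves
\begin{equation}\label{e:Z}
Z_u=z-\int_0^u\frac a{Z_w}\,dw+B_t-B_{t-u},\qquad0\le u\le t.
\end{equation}
The map $Z_u(a,t,\cdot)$ depends only on the increments of $B$ in $[t-u,t]$, and we have the concatenation property $f^a_t=f^a_{t-u}\circ Z_u$. Write $Z'_u=\partial_zZ_u=\exp\int_0^ua/Z^2$ and
$$S_u=\frac{|Z_u|}{Y_u},\qquad S^*_u=\max_{w\le u}S_w,\qquad A_u=\frac{Y_0|Z'_u|}{Y_u}.$$
Equation \eqref{e:Z} gives
\begin{equation}\label{e:basic}
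\begin{gathered}
d\log Y=\frac{a\,du}{|Z|^2},\qquad d\log A=-2S^{-2}\,d\log Y,\\
Y_u^2\le Y_0^2+2au,\qquad|X_u|\le|X_0|+\operatorname{osc}_{[t-u,t]}B.
\end{gathered}
\end{equation}
The last bound holds because the drift of $X$ points toward $0$. Note that $(Y_0/Y_u)^2\le A_u\le1$. The two quantities to be compared are
$$\ell(a,t,z)=\im z\,|(f^a_t)'(z)|=A_tY_t,\qquad K(a,t,z)=S_t^*.$$
For $z=i2^{-n}$ we denote them by $\ell_n(a,t)$ and $K_n(a,t)$.

If two starting points are at hyperbolic distance $D$, then their values of $Y_u$, $|Z_u|$ and $Y_0|Z_u'|$ agree up to a factor $e^{CD}$. This follows from the Schwarz lemma and the Koebe theorem, and we refer to it as \emph{distortion}. Almost surely,
\begin{equation}\label{e:levy}
|B_t-B_{t'}|\le C\sqrt{|t-t'|\log(e/|t-t'|)}\quad\text{on }[0,1].
\end{equation}
Let $\mathcal T_n=4^{-n}\mathbb Z\cap[0,1]$, and let $t_n$ be the largest point of $\mathcal T_n$ not exceeding $t$. By \eqref{e:basic} and \eqref{e:levy}, the solution from $i2^{-n}$ moves a hyperbolic distance $O(\log n)$ in time $t-t_n$. Hence
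\begin{equation}\label{e:grid}
\ell_n(a,t),\ K_n(a,t)\ \text{ agree with }\ \ell_n(a,t_n),\ K_n(a,t_n)\ \text{ up to a factor }Cn^C.
\end{equation}

We also need the forward flow of a point $x>0$, started at time $v$:
\begin{equation}\label{e:R}
R_t=x+\int_v^t\frac a{R}-(B_t-B_v),\qquad G_t=\partial_xR_t=\exp\Big(-\int_v^t\frac a{R^2}\Big),\qquad\U_t=\frac{R_t}{G_t}.
\end{equation}
In the clock $d\omega=dt/R_t^2$, the process $\log\U$ is a Brownian motion with drift $q/2$. By \cite[Propositions 2.3 and 2.4]{SZ}, for $0<x<x'$,
\begin{equation}\label{e:SZ}
\begin{gathered}
\Pb(\inf\U^x\le\theta)=\min(1,(\theta/x)^q),\\
\Pb(\inf\U^x\le\theta,\ \inf\U^{x'}\le\theta)\le C\theta^{2q}x^{-q}(x'-x)^{-q}.
\end{gathered}
\end{equation}
The constant is explicit in \cite{SZ} and is bounded for $a\in J$.

\subsection{ODE lemmas}

The next two lemmas hold for any continuous function $B$.

\begin{lemma}\label{l:stable}
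Let $a\in J$ and $L\ge1+\log(Y_t/Y_0)$. There is $c=c(J)$ with the following property. If $a',z'\in\mathbb C$ satisfy
$$|a'-a|\le\frac c{L^2K(a,t,z)},\qquad|z'-z|\le\frac{cY_0}L,$$
then $\tilde Z_u=Z_u(a',t,z')$ exists on $[0,t]$, is holomorphic in $(a',z')$, and
$$|\tilde Z_u-Z_u|\le\frac{Y_u}{10L},\qquad|\log(\tilde Z'_u/Z'_u)|\le1.$$
\end{lemma}

\begin{proof}
The difference $\Delta=\tilde Z-Z$ solves
$$\dot\Delta=\frac a{Z\tilde Z}\Delta-\frac{a'-a}{\tilde Z}.$$
As long as $|\Delta|\le Y/(10L)$, we have $|a/(Z\tilde Z)|\le(1+\frac1{9L})a/|Z|^2$, and so $|\exp\int_w^ua/(Z\tilde Z)|\le2Y_u/Y_w$. Variation of constants gives
$$\frac{|\Delta_u|}{Y_u}\le\frac{2|z'-z|}{Y_0}+\frac{3|a'-a|}a\int_0^uS\,d\log Y\le\frac{8c}L.$$
For small $c$ the bound on $\Delta$ therefore persists up to time $t$. It implies $|a'/\tilde Z^2-a/Z^2|\le L^{-1}a/|Z|^2$, which integrates to the second inequality. Holomorphy is standard.
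\end{proof}

\begin{lemma}\label{l:criterion}
Let $\mathcal T\subset[0,1]$ be compact, $c>0$, and $\beta>0$ noninteger.

(i) Suppose $\ell_n\le2^{-cn}K_n^{-\beta}$ on $J\times\mathcal T$ for large $n$. Then $\eta^a(t)=\lim_{y\downarrow0}f^a_t(iy)$ exists uniformly on $J\times\mathcal T$, and $a\mapsto\eta^a$ is in $C^\beta(J;C(\mathcal T))$.

(ii) Suppose $\ell_n\le2^{-cn}(|a-a_0|+1/K_n)^\beta$ on $J\times\mathcal T$ for large $n$. Then the limit exists uniformly, and $\|\eta^a-P(a)\|_{C(\mathcal T)}\le C|a-a_0|^\beta$ for a polynomial $P$.
\end{lemma}

\begin{proof}
Let $D_n(a)=f_t^a(i2^{-n})-f^a_t(i2^{1-n})$, which is an integral of $(f_t^a)'$ over a segment of bounded hyperbolic length. Put $r_n(a)=c'/(n^2K_n(a,t))$ with $c'$ small. By Lemma \ref{l:stable} and distortion, $D_n$ is holomorphic and bounded by $C\ell_n(a,t)$ on the disc of radius $2r_n(a)$ about $a$. Also $r_n(a')\asymp r_n(a)$ for real $a'$ in this disc. By Cauchy's estimate,
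\begin{equation}\label{e:cauchy}
|D_n^{(j)}(a')|\le C_j\,\ell_n(a,t)\,r_n(a)^{-j}\qquad\text{for }|a'-a|\le r_n(a).
\end{equation}
Let $k=\lfloor\beta\rfloor$.

In case (i), $\ell_n\le2^{-cn/2}r_n^\beta$ for large $n$. So the derivatives of $D_n$ up to order $k$ are $O(2^{-cn/2})$. Let $h=|a-a'|$. If $h\le\max(r_n(a),r_n(a'))$, use \eqref{e:cauchy} with $j=k+1$. Otherwise use it with $j=k$ at both points. Either way,
$$|D_n^{(k)}(a)-D_n^{(k)}(a')|\le C2^{-cn/2}h^{\beta-k}.$$
All these functions are continuous in $(a,t)$, and we sum over $n$. Distortion takes care of nondyadic $y$.

In case (ii), let $h=|a-a_0|$ and let $P_n$ be the Taylor polynomial of $D_n$ at $a_0$ of degree $k$. If $h\le r_n(a_0)$, then \eqref{e:cauchy} gives $|D_n(a)-P_n(a)|\le C2^{-cn/2}h^\beta$. Otherwise $r_n(a)\le Ch$, and then $D_n(a)$ and each term of $P_n(a)$ separately satisfy this bound. Again we sum over $n$.
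\end{proof}

When $\mathcal T=[0,1]$, the continuity of the limit implies that the Loewner chain is generated by $\eta^a$ \cite[Theorem 4.1]{RS}.

\section{Properties of $Z_u(a,t,z)$}\label{s:properties}

From now on $B$ is a Brownian motion. For fixed $t$, so is $u\mapsto B_t-B_{t-u}$. Define
$$p(r)=r+\frac r{2a}-\frac{r^2}{4a},\qquad m(r)=2r-\frac{r(r-1)}{2a}.$$
By It\^o's formula, $\log|Z|$ has drift $-(1+\frac1{2a})(1-2S^{-2})\,d\log Y$ and quadratic variation $a^{-1}(1-S^{-2})\,d\log Y$. Hence for any real $p,m,r$ the drift of $A^pY^mS^r$ is
\begin{equation}\label{e:ito}
A^pY^mS^r\big[m-m(r)+2(p(r)-p)S^{-2}\big]\,d\log Y.
\end{equation}
In particular
$$M^r=A^{p(r)}Y^{m(r)}S^r=Y_0^{p(r)}|Z'|^{p(r)}Y^{-r^2/4a}|Z|^r$$
is a positive local martingale, and so a supermartingale. Note that $M^1=A^dY^2S$.

\begin{lemma}\label{l:one}
Let $z=iy$, $u\le t\le1$, $r\ge1$ and $0<b<4a+1-2r$. Then
$$\E[M^r_u(S_u^*)^b]\le Cy^{m(r)}\log(2+1/y),$$
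where $C$ is locally bounded in $(a,r,b)$.
\end{lemma}

\begin{proof}
Choose $b'\in(b,4a+1-2r)$. The function $m$ is concave and symmetric about $2a+1/2$, so $m(r+b')>m(r)$. By \eqref{e:ito}, the drift of $M^rS^{b'}$ is negative when $S$ is large. It is therefore always at most $CM^r\,d\log Y$. Optional stopping at the times when $Y$ reaches given levels yields
$$\E\int_0^tM^r\,d\log Y\le Cy^{m(r)}\log(2+1/y).$$
So $\E[M^r_\tau S_\tau^{b'}]$ obeys the same bound for every stopping time $\tau\le t$. Stopping when $S$ reaches $2^j$ gives
$$\E[M^r_u;\,S^*_u\ge2^j]\le C2^{-jb'}y^{m(r)}\log(2+1/y).$$
Multiply by $2^{(j+1)b}$ and sum over $j\ge0$.
\end{proof}

For $\mu>0$ and $\Lambda\ge1$, let $\mathcal D(\mu,\Lambda)=\{w:\im w\ge\mu/\Lambda,\ |w|\le\Lambda\mu\}$.

\begin{lemma}\label{l:two}
Let $r>1$ and $p=p(r)$. Suppose $\rho/2\le|z|\le16\rho$ and $\im z=\theta\rho\le\rho/2$. Then
$$\E\big[\ell(a,v,z)^p\,\ell(a,v,i\rho)^{d-p};\ f_v^a(z),f^a_v(i\rho)\in\mathcal D(\mu,\Lambda)\big]\le C\Lambda^C\mu^{d-2}\rho^2\theta^{p-r^2/4a}.$$
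\end{lemma}

\begin{proof}
Let $Z$ and $W$ be the solutions from $z$ and $i\rho$, and put $g=r(r-1)/(2a)>0$. The logarithms of $M^r(Z)$ and $M^{1-r}(W)$ have covariation $r(1-r)\re(1/Z)\re(1/W)\,du$. On the other hand,
$$\frac d{du}\log\big(|Z-W||Z-\overline W|\big)=2a\re(1/Z)\re(1/W).$$
Therefore
\begin{multline*}
N=|Z'|^p(\im Z)^{-r^2/4a}|Z|^r\cdot|W'|^{p(1-r)}(\im W)^{-(1-r)^2/4a}|W|^{1-r}\\
\cdot|Z-W|^g|Z-\overline W|^g
\end{multline*}
is a positive local martingale, and $N_0\le C\theta^{-r^2/4a}\rho^{2-d+g}$. The Koebe theorem gives $|Z-W|\ge c\rho|W'|$, and $p(1-r)+g=d-p$. So on the event in the statement,
$$N_v\ge c\Lambda^{-C}\mu^{2-d}\rho^g|Z_v'|^p|W_v'|^{d-p}.$$
Now use $\E N_v\le N_0$ and multiply by $(\theta\rho)^p\rho^{d-p}$.
\end{proof}

Let $\mathcal N(v,\rho,\theta)$ be the event that for \emph{some} $a\in J$, $t\ge v$ and $y>0$, the solution $Z(a,t,iy)$ has $|X_{t-v}|>\rho$ and $Y_{t-v}<\theta\rho$. This event depends only on the increments of $B$ after time $v$. The next lemma says that allowing all $a\in J$ costs almost nothing.

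\begin{lemma}\label{l:near}
If $1/2<a_1<\min J$, then $\Pb(\mathcal N(v,\rho,\theta))\le C\theta^{4a_1-2}$.
\end{lemma}

\begin{proof}
Choose $C_0$ so that $aC_0^2/(1+C_0^2)\ge a_1$ on $J$. We may assume $\theta<1/C_0$ and, by symmetry, $X_u>\rho$, where $u=t-v$. Let $u_0$ be the last time before $u$ at which $X=C_0Y$. On $[u_0,u]$ we have $a/|Z|^2\ge a_1/X^2$.

Let $\hat X$ be the real solution of \eqref{e:Z} with parameter $a_1$ and $\hat X_{u_0}=X_{u_0}$. By comparison, $\hat X\ge X>0$ on $[u_0,u]$. Hence
$$\hat X_{u_0}\exp\int_{u_0}^u\frac{a_1}{\hat X^2}\le C_0Y_{u_0}\exp\int_{u_0}^u\frac a{|Z|^2}=C_0Y_u.$$
Read in forward time, $\hat X$ is the flow \eqref{e:R} with parameter $a_1$, started at time $v$ from $x=\hat X_u>\rho$. The inequality shows that $\inf\U^x\le C_0\theta\rho$.

Since $G_t^x$ increases with $x$, we have $\U_t^{x'}\le\U^x_t+x'-x$ for $x'>x$. So the set $\{x'>\rho:\inf\U^{x'}\le2C_0\theta\rho\}$ has length at least $C_0\theta\rho$. By \eqref{e:SZ}, its expected length is at most $C\rho\theta^{4a_1-1}$. Markov's inequality finishes the proof.
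\end{proof}

\begin{lemma}\label{l:locate}
Almost surely, for all large $n$, all $a\in J$ and all $t\in[0,1]$:

(i) If $2^{-n}\le y\le n$, then $|Z_u(a,t,iy)|\le n\sqrt{t+y^2}$ for all $u$, and $f^a_t(iy)\in\mathcal D(\sqrt{t+y^2},2^{\e n})$.

(ii) If $K_n(a,t)$ exceeds a large constant, then there are dyadic numbers $\rho\in[2^{-n},n]$ and $\theta\asymp1/K_n(a,t)$, and a time $v\in n^{-2}\rho^2\mathbb Z$ with $0\le v\le t\le v+C\rho^2$, such that $z=Z_{t-v}(a,t,i2^{-n})$ satisfies
$$\rho<|\re z|<5\rho,\qquad\theta\rho/2\le\im z<\theta\rho.$$
In particular $\mathcal N(v,\rho,\theta)$ occurs. The constants here are not random.
\end{lemma}

\begin{proof}
We first explain how to move to a grid time. Suppose $2\rho\le|X_u|<4\rho$ with $\rho\in[4^{-n},n]$ dyadic. Let $v$ be the largest point of $n^{-2}\rho^2\mathbb Z$ not exceeding $t-u$. By \eqref{e:levy}, $B$ oscillates by $o(\rho)$ on $[v,t-u]$. So $\rho<|X|<5\rho$ and $Y\le2Y_u$ on $[u,t-v]$.

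(i) The upper bound follows from \eqref{e:basic} and \eqref{e:levy}. Suppose $Y_t<2^{-\e n}\sqrt{t+y^2}$, which forces $t\ge y^2$. Since
$$at=\int_0^t|Z|^2\,d\log Y\le Cn\max|Z|^2,$$
we have $|X_u|\ge4\sqrt t/n$ for some $u$. Moving to a grid time, we find that $\mathcal N(v,\rho,2n2^{-\e n})$ occurs with $v\le n^2\rho^2$. There are $O(n^5)$ such pairs $(v,\rho)$. Lemma \ref{l:near} and Borel--Cantelli exclude this for large $n$.

(ii) Let $u$ maximize $S$. Then $au=\int_0^uS^2Y^2\,d\log Y\le|Z_u|^2/2$ and $|X_u|\asymp|Z_u|=K_nY_u$. Move to a grid time.
\end{proof}

\section{Smoothness of $\gamma$ in $\kappa$}\label{s:smooth}

This section proves the following estimate, which is the quantitative form of the positive results.

\begin{proposition}\label{p:main}
Let $\beta<\bu$ and $\beta'<\bp$ be positive, with the exponents evaluated at $a_0$. If $J$ is small enough, there is $c>0$ such that almost surely, for all large $n$,
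$$\ell_n\le2^{-cn}K_n^{-\beta}\quad\text{and}\quad\ell_n\le2^{-cn}\big(|a-a_0|+1/K_n\big)^{\beta'}\quad\text{on }J\times[0,1].$$
\end{proposition}

In this section $y=2^{-n}$. We write $U\preceq V$ if $U\le2^{C\e n}V$ for all large $n$, uniformly in the other variables, and almost surely if the quantities are random. The quantities that we raise to powers lie between $2^{-Cn}$ and $2^{Cn}$. So in a relation $\preceq$ it does not matter at which point of $J$ the exponents $d,q,p,m$ are evaluated. By \eqref{e:grid}, we may assume $t\in\mathcal T_n$. Two observations will be used repeatedly.

\emph{Expectations.} Given at most $n^C$ nonnegative random variables $U$ for each $n$, all of them satisfy $U\preceq\E U$, by Markov's inequality and Borel--Cantelli.

\emph{Averaging.} Consider the solution from a point $i\rho$ with $y\le\rho\le n$. Let $F(a)$ be a product of bounded powers of $A,Y,S,S^*$ at given times. By Lemma \ref{l:stable}, $F$ and $K$ are constant up to $\preceq$ on $\{a'\in J:|a'-a|\le c/(n^2K)\}$. Hence $F(a)\preceq\int FK\,da'$, where the integral is over this interval or any larger one.

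\begin{lemma}\label{l:decay}
There is $c_0>0$, depending only on $a_0$, such that $\ell_n\preceq y^{c_0}$.
\end{lemma}

\begin{proof}
Fix $1<r<\min(2,2a_0)$. Then $m(r)>2$, $\zeta:=m(r)-p(r)\in(0,2)$, and $b=1$ is allowed in Lemma \ref{l:one}. We have $\ell_n^{p(r)}\le Y_t^{-\zeta}M_t^r$. So Lemma \ref{l:locate}(i) and averaging give
$$\ell_n^{p(r)}\preceq\sum_{t\in\mathcal T_n}(t+y^2)^{-\zeta/2}\int_JM_t^rS_t^*\,da'.$$
The expectation of the right side is $\preceq y^{m(r)-2}$.
\end{proof}

\begin{lemma}\label{l:point}
$\ell_n\preceq(|a-a_0|+1/K_n)^{q/d}$.
\end{lemma}

\begin{proof}
Let $h$ be dyadic with $h/2<|a-a_0|+1/K_n\le h$. There are $O(n)$ possible values. With $b=q-\e$, the same argument gives
$$\ell_n^dK_n^{b-1}\preceq\sum_{t\in\mathcal T_n}(t+y^2)^{d/2-1}\int_{J\cap[a_0-2h,a_0+2h]}M^1_t(S_t^*)^b\,da'.$$
By Lemma \ref{l:one}, the expectation is $\preceq h$. Thus $\ell_n^d\preceq hK_n^{1-q}\le h^q$.
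\end{proof}

The next lemma bounds the size of a piece of curve on which a near contact can occur. Put $\bar\ell(v,\rho)=\sup_{a\in J}\ell(a,v,i\rho)$.

\begin{lemma}\label{l:size}
Let $\rho\in[y,n]$ and $\theta\in[y^2,1]$ be dyadic, and $v\in n^{-2}\rho^2\mathbb Z\cap[0,1]$. If $\mathcal N(v,\rho,\theta)$ occurs, then $\bar\ell(v,\rho)^d\preceq\theta^{q-1}$.
\end{lemma}

\begin{proof}
Using the solutions $Z(a',v,i\rho)$, we have on this event
$$\bar\ell(v,\rho)^d\preceq\sum_v\mathbf 1_{\mathcal N(v,\rho,\theta)}(v+\rho^2)^{d/2-1}\int_JM_v^1S_v^*\,da'.$$
The integral depends on $B|_{[0,v]}$, so it is independent of the indicator. By Lemma \ref{l:one}, and Lemma \ref{l:near} with $a_1=a_0-\e$, the expectation is
$$\preceq\theta^{q-1}\sum_v\rho^2(v+\rho^2)^{d/2-1}\preceq\theta^{q-1}.\qedhere$$
\end{proof}

\begin{lemma}\label{l:unif}
$\ell_n\preceq K_n^{-\bu}$.
\end{lemma}

\begin{proof}
The number $s_+<1$ is the positive root of $(4+\kappa)^2s^2=8\kappa(1+s)$. This says that the quadratic equation $1+r^2/4a=s_+p(r)$ has a double root $r$. Fix this root for $a=a_0$ and write $p=p(r)$. Then
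\begin{equation}\label{e:r}
(r-1)(1-r/2a)=p-1-r^2/4a=(1-s_+)p>0.
\end{equation}
So $1<r<2a_0$ and $p>p(1)=d$.

Since $\ell_n\le C$, we may assume that $K_n$ is large. Take $\rho,\theta,v$ from Lemma \ref{l:locate}(ii) and put $u=t-v$. For $a'\in J$ let $z=Z_u(a',t,iy)$ and
$$U(a')=A_u^d\,\ell(a',v,z)^p\,\ell(a',v,i\rho)^{d-p}\,\mathbf 1_{E_1\cap E_2},$$
where
\begin{align*}
E_1&=\{\rho/2\le|z|\le16\rho,\ \theta\rho/4\le\im z\le2\theta\rho\},\\
E_2&=\{f_v^{a'}(z),\,f_v^{a'}(i\rho)\in\mathcal D(\sqrt{t+y^2},4^{\e n})\}.
\end{align*}
The event $E_1$ holds on the averaging interval around $a$, by Lemma \ref{l:stable}. The event $E_2$ holds for all $a'$ by Lemma \ref{l:locate}(i), because $f^{a'}_v(z)=f^{a'}_t(iy)$ and because $v+\rho^2$ and $t+y^2$ agree up to a factor $Cn^2$. Since $d-p<0$, averaging gives
\begin{equation}\label{e:avg}
A_u^d\,\ell(a,v,z)^p\,\bar\ell(v,\rho)^{d-p}\preceq\theta^{-1}\sum_{t,v}\int_JU(a')\,da'.
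\end{equation}
The left side is evaluated at $a$. On the right, $\rho$ and $\theta$ are fixed, $t$ runs over $\mathcal T_n$, and $v$ runs over the $O(n^2)$ grid times in $[t-C\rho^2,t]$.

For deterministic $t$ and $v$, the pair $(z,A_u)$ is independent of $B|_{[0,v]}$. On $E_1$ we have $Y_u\asymp\theta\rho$ and $S_u\asymp1/\theta$. So Lemma \ref{l:one}, with exponents $1$ and $b=q-\e$, gives $\E[A_u^d;E_1]\preceq y^2\rho^{-2}\theta^{q-1}$. Applying Lemma \ref{l:two} conditionally on $(z,A_u)$, we get
$$\E U(a')\preceq y^2(t+y^2)^{d/2-1}\theta^{q-1+p-r^2/4a}.$$
By \eqref{e:r}, the right side of \eqref{e:avg} is therefore $\preceq\theta^{q-1+(1-s_+)p}$.

Finally, $\ell_n(a,t)=A_u\ell(a,v,z)$ and $A_u^p\le A_u^d$. With Lemma \ref{l:size} we obtain
$$\ell_n^p\preceq\theta^{q-1+(1-s_+)p}\,\theta^{(q-1)(p-d)/d}=\theta^{p\bu}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
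Write $\ell_n=\ell_n^{1-\beta/\bu}\ell_n^{\beta/\bu}$. Apply Lemma \ref{l:decay} to the first factor and Lemma \ref{l:unif} to the second, and take $\e$ small. The second inequality follows in the same way from Lemma \ref{l:point}.
\end{proof}

\begin{proof}[Proof of the positive halves of Theorems \ref{t:uniform} and \ref{t:pointwise}, and of Theorem \ref{t:times}(i)]
For the first two, combine Proposition \ref{p:main} with Lemma \ref{l:criterion}. A compact parameter interval is covered by finitely many intervals $J$, and countably many intervals and exponents suffice.

Now fix $t$. If $K_n(a,t)\ge2^{\e n}$ for some $a\in J$, then by Lemma \ref{l:locate}(ii) one of $O(n^3)$ events $\mathcal N(v,\rho,C2^{-\e n})$ occurs. By Lemma \ref{l:near} this happens for only finitely many $n$. Given any $\beta$, take $\e$ small. Then Lemma \ref{l:decay} shows that Lemma \ref{l:criterion}(i) applies with $\mathcal T=\{t\}$.
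\end{proof}

\section{Sharpness of the exponents}\label{s:sharp}

The negative results follow from one proposition.

\begin{proposition}\label{p:sharp}
Fix an interval $I\subset(0,1)$, a neighborhood of $a_0$, an integer $k$, and $\beta>\bu$, evaluated at $a_0$. Almost surely, for every small dyadic $\theta$ there are $t\in I$ and $a$ in the neighborhood such that
$$\max_{|a'-a|\le\theta}|\eta^{a'}(t)-P(a')|\ge\theta^\beta$$
for all polynomials $P$ of degree at most $k$. If $\beta>\bp$, this holds with $a=a_0$.
\end{proposition}

Besides \eqref{e:SZ}, the proof uses three known results.
\begin{itemize}
\item \cite{Be} For fixed $a$, the curve $\eta^a$ almost surely has Hausdorff dimension $d$. By scaling and the Markov property, so does the image of every time interval.
\item \cite[Corollary 1.3]{GMS} Fix $a$ and $0<s<s_+$. The set of $x\in\mathbb R$ with $f_1^a(x)\in\HH$ and $|(f_1^a)'(x+iy)|=y^{-s+o(1)}$ as $y\downarrow0$ almost surely has Hausdorff dimension
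$$\xi(s)=1-\frac{(4+\kappa)^2s^2}{8\kappa(1+s)}>0.$$
\item \cite[Corollary 4.18]{P}, with distortion. Let $F$ be univalent on $\HH$. Every subinterval of $[x-\delta,x+\delta]$ of length $c\delta$ contains a point $x'$ with
\begin{equation}\label{e:radial}
\int_0^\delta|F'(x'+iy)|\,dy\le C(c)\,\delta\,|F'(x+i\delta)|.
\end{equation}
\end{itemize}

We treat the two assertions together, using numbers $s$ and $\chi$.
\begin{itemize}
\item In the \emph{uniform case}, $s$ is slightly less than $s_+$, and $\chi=1$.
\item In the \emph{pointwise case}, $s=1/(2a_0)$ and $\chi=\xi(s)=d(1-s)$. Since $\chi>0$, we have $s<s_+$.
\end{itemize}
Then
\begin{equation}\label{e:target}
\frac{q-\chi}d+1-s
\end{equation}
is as close as we wish to $\bu$ in the first case, and equals $\bp$ in the second.

Take $J$ so small that $s<s_+$ on $J$, and that for some compact $\mathcal K_0\subset\HH$,
\begin{equation}\label{e:K0}
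\Pb(\eta^a(1)\in\mathcal K_0\text{ for all }a\in J)\ge1/2.
\end{equation}
This is possible because $\eta^{a_0}(1)\in\HH$ almost surely and $\eta^a(1)$ is continuous in $a$. Below, $\theta$ is a small dyadic number, $L=\log(1/\theta)$, $\delta=\theta^{1-\e}$, and $o(1)$ refers to $\theta\to0$.

\subsection{Rough points}

Given $T>0$ and a compact set $\mathcal K\subset\HH$, call $(a,x)\in J\times[1,2]$ \emph{rough} if
$$|(f_T^a)'(x+i\theta)|\ge\theta^{-s+\e},\qquad|(f_T^a)'(x+i\delta)|\le\theta^{\e s/2}|(f_T^a)'(x+i\theta)|,$$
the half-disc $Q=\{z\in\HH:|z-x|\le3\delta\}$ is mapped by $f_T^a$ into $\mathcal K$, and $\sup_{[0,T]}|B|\le L$. Call a finite set of pairs $(a,x)$ \emph{separated} if its first coordinates, or its second coordinates, are pairwise at least $\theta$ apart.

\begin{lemma}\label{l:rough}
There are $T$, $\mathcal K$, $c>0$ and a probability measure $\nu$ on the middle half of $J$ with the following property. For small $\theta$ and every Borel set $\mathcal A$, the largest separated set of rough pairs with $a\in\mathcal A$ has expected size at least $c\,\nu(\mathcal A)\theta^{-\chi+\e}$. In the pointwise case, $\nu$ is the point mass at $a_0$.
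\end{lemma}

\begin{proof}
Fix $a$. Apart from $0$, the set in the theorem of \cite{GMS} is covered by countably many sets defined by conditions of this form:
\begin{itemize}
\item $\pm x\in[2^j,2^{j+1}]$;
\item $y^{-s+\e s/4}\le|(f_1^a)'(x+iy)|\le y^{-s-\e s/4}$ for all $y\le y_0$;
\item the half-disc of radius $y_0$ about $x$ is mapped into a given compact subset of $\HH$.
\end{itemize}
With positive probability, one fixed set of this kind is nonempty and has dimension greater than $\xi(s)-\e$. By symmetry and scaling we may move it to $[1,2]$, replacing time $1$ by $T=4^{-j}$. Its points then give rough pairs for all small $\theta$.

A set of dimension greater than $\chi-\e$ contains $\theta^{-\chi+\e}$ points that are $\theta$ apart, for all small $\theta$. This settles the pointwise case.

In the uniform case, we have shown that each $a$ belongs to a rough pair with probability at least $c$ for all $\theta\le\theta_0$, for some $(T,\mathcal K,c,\theta_0)$ from a countable list. One choice works for a set of $a$ of positive measure in the middle half of $J$. Let $\nu$ be normalized Lebesgue measure on this set. By Fubini's theorem, the set of $a\in\mathcal A$ that belong to a rough pair has expected length at least $c\,\nu(\mathcal A)$. A set of length $l$ contains $l/(2\theta)$ points that are $\theta$ apart.
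\end{proof}

\subsection{Sliding points}

Next we make the curve return close to a given point. Let $\iota>0$ be a small constant, chosen in Lemma \ref{l:second}, and let $T'=T+5\iota$. Divide $[T,T']$ into intervals $I_1,\dots,I_5$ of length $\iota$. On $I_j$, write $-B$ as a linear function with increment $w_j$ plus a Brownian bridge. Let $\mathcal M$ be the event that the five bridges and the numbers $w_1,w_2,w_3-5,w_4,w_5$ are all at most $1/100$ in absolute value.

For $(a,x)\in J\times[1,2]$, start the flow \eqref{e:R} from $x$ at time $T$. On $\mathcal M$ it stays in $[0.9,7.1]$ until time $T'$, and
\begin{equation}\label{e:tame}
R\in[0.9,2.1]\text{ on }I_1\cup I_2,\qquad R\in[5.9,7.1]\text{ on }I_4\cup I_5.
\end{equation}
Let $\tau$ be the first time that $\U=\theta$, and put $\varrho=R_\tau$. Recall that $d\omega=dt/R_t^2$. Let $\mathcal E(a,x)$ be the event that $\mathcal M$ occurs, $\tau<\infty$, and:
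\begin{enumerate}
\item[(a)] $\int_T^\tau d\omega\le L^2$, and $\U_{t'}\le\min(\theta^{-5\e},\theta^{-1/2}\U_t)$ for $T\le t\le t'\le\tau$;
\item[(b)] $V:=\int_T^\tau\U\,d\omega\ge\theta^{-3\e}$;
\item[(c)] $\int_T^\tau(\theta/\U)\,d\omega\le10$;
\item[(d)] for all $a'\in J$, the curve with parameter $a'$ driven by $B_{\tau+\cdot}-B_\tau$ exists and is in $\varrho\mathcal K_0$ at time $\varrho^2$.
\end{enumerate}

\begin{lemma}\label{l:slide}
$\Pb(\mathcal E(a,x))\ge\theta^{q+C\e}$. On this event, $t_*:=\tau+\varrho^2\le\theta^{-11\e}$. Moreover, for $a'\in J$ with $|a'-a|\le\theta$ we have $\eta^{a'}(t_*)=f_T^{a'}(z(a'))$, where
$$|z(a')-x(a')|\le C\theta,\qquad\im z(a')\ge\theta/C,$$
and $x(a')$ is a continuous real function with $x(a')=x-(1+o(1))V(a'-a)$.
\end{lemma}

\begin{proof}
After $\mathcal M$ has occurred, let $\U$ run until it reaches $\theta^{-4\e}$. It then falls to $\theta$ with probability $\theta^{q(1+4\e)}$. Conditioned on this, $\log\U$ is a Brownian motion with drift $q/2$ in the first phase and $-q/2$ in the second. So (a) and (b) hold with conditional probability $1-o(1)$. The first phase contributes $o(1)$ to the integral in (c), in probability. In the second phase the expected occupation density of $\log\U$ is at most $2/q$, so the expected contribution is at most $2$. By the strong Markov property and \eqref{e:K0}, (d) has conditional probability at least $1/2$. This gives the lower bound. The bound on $t_*$ follows from (a), since $dt=R^2d\omega$ and $R\le\U$.

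Let $\tilde R$ solve \eqref{e:R} with parameter $a'$, backward in time from $\tilde R_\tau=\varrho$. Then
$$\tilde R_t-R_t=-(a'-a)\int_t^\tau\exp\Big(\int_t^{t'}\frac a{R\tilde R}\Big)\frac{dt'}{\tilde R_{t'}}.$$
As long as $|\tilde R-R|\le L^{-3}R$, the first part of (a) lets us replace $\tilde R$ by $R$ on the right at the cost of a factor $1+o(1)$. Thus
\begin{equation}\label{e:shadow}
\frac{\tilde R_t-R_t}{R_t}=-(1+o(1))(a'-a)\int_t^\tau\frac{\U_{t'}}{\U_t}\,d\omega(t').
\end{equation}
By (a) this is $O(\theta^{1/2}L^2)$, so the bound persists down to $t=T$. Put $x(a')=\tilde R_T$. Since $\U_T=R_T$, equation \eqref{e:shadow} at $t=T$ is the stated formula.

Let $H=Z_{\tau-T}(a',\tau,\cdot)$. Real backward solutions from points larger than $\varrho$ stay above $\tilde R$. So $H$ extends by reflection to a univalent function on $\mathbb C\setminus(-\infty,\varrho]$. We have $H(\varrho)=x(a')$, the derivative $H'$ decreases on $[\varrho,\infty)$, and
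$$\varrho H'(\varrho)=\varrho\exp\int_T^\tau\frac{a'}{\tilde R^2}=(1+o(1))\theta.$$
If $\hat R$ is the backward solution from $2\varrho$, then $\hat R_t-\tilde R_t\le\varrho\exp\int_t^\tau a'/\tilde R^2\le2\theta G_t$. Hence by (c),
$$\log\frac{H'(\varrho)}{H'(2\varrho)}=\int_T^\tau\Big(\frac{a'}{\tilde R^2}-\frac{a'}{\hat R^2}\Big)\le C\int_T^\tau\frac\theta\U\,d\omega\le C.$$
So $\varrho H'(2\varrho)\asymp\theta$ and $H(2\varrho)=x(a')+O(\theta)$. By concatenation, $z(a')=H(\zeta)$, where $\zeta\in\varrho\mathcal K_0$ is the point in (d). The Koebe theorem in the slit plane gives $|H(\zeta)-H(2\varrho)|\le C\theta$ and $2\im H(\zeta)=|H(\zeta)-H(\bar\zeta)|\ge\theta/C$.
\end{proof}

The next lemma is a transversality argument, of the kind used in projection theorems.

\begin{lemma}\label{l:second}
If $\mathcal P\subset J\times[1,2]$ is a deterministic separated set, then
$$\Pb\Big(\bigcup_{(a,x)\in\mathcal P}\mathcal E(a,x)\Big)\ge|\mathcal P|\,\theta^{q+C\e}.$$
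\end{lemma}

\begin{proof}
Let $R$ and $\tilde R$ be the flows of two pairs $(a,x)$ and $(\tilde a,\tilde x)$, and put $\Delta=|a-\tilde a|+|x-\tilde x|$. We claim that the law of $(R_{T'},\tilde R_{T'})$, restricted to $\mathcal M$, has density at most $C/\Delta$.

On $[T,T']$ we have $R-\tilde R=x-\tilde x+O(\iota\Delta)$, so
$$\sqrt a\,\tilde R-\sqrt{\tilde a}\,R=(\sqrt a-\sqrt{\tilde a})R-\sqrt a\,(x-\tilde x)+O(\iota\Delta).$$
The affine function of $R$ on the right has modulus at least $c\Delta$ throughout one of the two ranges in \eqref{e:tame}. Fix $\iota$ small. Then for $j=1$ or $j=4$, depending only on the two pairs, $a/R^2-\tilde a/\tilde R^2$ has a fixed sign and modulus at least $c\Delta$ on $I_j\cup I_{j+1}$.

Condition on everything except $(w_j,w_{j+1})$, which ranges over a square. We have $\partial R_{T'}/\partial w_j=\iota^{-1}\int_{I_j}G_{T'}/G_t\,dt>0$, and similarly for the other three partial derivatives. So the Jacobian of $(w_j,w_{j+1})\mapsto(R_{T'},\tilde R_{T'})$ is
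$$\frac{G_{T'}\tilde G_{T'}}{\iota^2}\int_{I_j}\int_{I_{j+1}}\frac1{G_{t'}\tilde G_t}\Big[\exp\Big(-\int_t^{t'}\Big(\frac a{R^2}-\frac{\tilde a}{\tilde R^2}\Big)\Big)-1\Big]dt'\,dt.$$
It has a fixed sign and modulus at least $c\Delta$. The level sets of $R_{T'}$ in the square are connected, because $R_{T'}$ increases in both variables, and $\tilde R_{T'}$ is strictly monotone along them. So the map is injective, and the claim follows.

Let $\mathcal C_a$ be the set of points in $[5,8]$ whose flow, started at time $T'$, has $\inf\U\le\theta$. These sets are independent of $B|_{[0,T']}$. By \eqref{e:SZ} and $q>1$, their lengths satisfy $\E|\mathcal C_a|^2\le\theta^{q+1-C\e}$. Since $G_{T'}\le1$, the event $\mathcal E(a,x)$ implies $R_{T'}\in\mathcal C_a$. So $\Pb(\mathcal E(a,x))\le\theta^{q-C\e}$, and by the claim and Cauchy--Schwarz,
$$\Pb\big(\mathcal E(a,x)\cap\mathcal E(\tilde a,\tilde x)\big)\le\frac C\Delta\,\E\big[|\mathcal C_a||\mathcal C_{\tilde a}|\big]\le\frac C\Delta\,\theta^{q+1-C\e}.$$
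For each pair in $\mathcal P$, the sum of $1/\Delta$ over the other pairs is at most $CL/\theta$. Hence the number of events that occur has second moment at most $|\mathcal P|\theta^{q-C\e}$. Its mean is at least $|\mathcal P|\theta^{q+C\e}$, and the second moment inequality finishes the proof.
\end{proof}

\subsection{Loss of smoothness}

For $v\ge0$ and $\rho>0$, consider the Brownian motion $\hat B=\rho^{-1}(B_{v+\rho^2\cdot}-B_v)$. Say that $(v,\rho)$ \emph{succeeds at $a$} if, for $\hat B$, some pair $(a,x)$ is rough and $\mathcal E(a,x)$ occurs. This depends only on the increments of $B$ in the \emph{block} $[v,v+\rho^2\theta^{-11\e}]$. Roughness and the events $\mathcal E$ involve disjoint time intervals. So Lemmas \ref{l:rough} and \ref{l:second} give, for every Borel set $\mathcal A$,
\begin{equation}\label{e:success}
\Pb\big((v,\rho)\text{ succeeds at some }a\in\mathcal A\big)\ge\nu(\mathcal A)\,\theta^{q-\chi+C\e}.
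\end{equation}

\begin{lemma}\label{l:loss}
Fix $\sigma>0$ and $k$. Suppose that $(v,\rho)$ succeeds at a point $a$ of the middle half of $J$, that its block lies in $[0,1]$, and that
$$\rho\ge\theta^C,\qquad\ell(a,v,i\rho)\ge\theta^\sigma,\qquad K(a,v,i\rho)\le1/\theta.$$
If $\theta$ is small, there is a time $t$ in the block such that
$$\max_{|a'-a|\le\theta}|\eta^{a'}(t)-P(a')|\ge\theta^{\sigma+1-s+2\e}$$
for all polynomials $P$ of degree at most $k$.
\end{lemma}

\begin{proof}
We may increase $k$ so that $\e k>\sigma+2$. Take $t_*$, $V$, $x(\cdot)$ and $z(\cdot)$ from Lemma \ref{l:slide}, applied to $\hat B$. Put $t=v+\rho^2t_*$, $z_0=x+i\delta$, and
$$F_{a'}(z)=f^{a'}_{v+\rho^2T}(\rho z)=f^{a'}_v\big(\rho\hat f_T^{a'}(z)\big),\qquad F=F_a.$$
Then $\eta^{a'}(t)=F_{a'}(z(a'))$. Roughness and distortion give
$$\ell_*:=\theta|F'(x+i\theta)|\ge c\,\theta^{\sigma+1-s+\e},\qquad\theta|F'(z_0)|=o(\ell_*).$$

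Let $z\in Q$ with $\im z\ge\theta/C$. Along the solution from $\rho z$ we have $S\le CL/\theta$ for the first $\rho^2T$ units of time, by \eqref{e:basic}. The solution is then in $\rho\mathcal K$, so afterwards $S\le CK(a,v,i\rho)$. Thus Lemma \ref{l:stable} applies on the disc $|a'-a|\le\theta/L^4$, and the Schwarz lemma gives
\begin{equation}\label{e:frozen}
F_{a'}'(z)=F'(z)\big(1+O(L^4|a'-a|/\theta)\big).
\end{equation}
We work on the interval $|a'-a|\le h$, where $h=2\delta/V\le2\theta^{1+2\e}$. The function $a'\mapsto F_{a'}(z_0)-F(z_0)$ is holomorphic and bounded on the disc. On the interval it therefore differs from its Taylor polynomial of degree $k$ by $O(\theta^{\e k})=o(\ell_*)$. If the conclusion fails, then on this interval
$$\phi(a'):=F_{a'}(z(a'))-F_{a'}(z_0)=P_1(a')+o(\ell_*)$$
for a polynomial $P_1$ of degree at most $k$.

Choose $x_0,\dots,x_k\in[x-\delta,x+\delta]$, pairwise $c\delta$ apart, satisfying \eqref{e:radial}. By Lemma \ref{l:slide} there are points $a_j$ in the interval, pairwise $ch$ apart, with $x(a_j)=x_j$. Integrate \eqref{e:frozen} from $z_0$ to $z(a_j)$ through $x_j+i\delta$ and $x_j+i\theta$. This gives
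$$|\phi(a_j)|\le C\delta|F'(z_0)|=o(\ell_*\delta/\theta).$$
By Lagrange interpolation, $P_1'=o(\ell_*V/\theta)$ on the interval. Let $b=a+C_1\theta/V$, with the constant $C_1$ so large that $|z(b)-z(a)|\ge\theta$. It follows that $\phi(b)-\phi(a)=o(\ell_*)$.

On the other hand,
$$\phi(b)-\phi(a)=F(z(b))-F(z(a))+\int_{z_0}^{z(b)}(F_b'-F').$$
The first difference has modulus at least $c\ell_*$, by the Koebe theorem. Take the integral through $x+i\theta$, and use \eqref{e:frozen} with the Koebe bound $|F'(x+iy)|\le(y/\theta)|F'(x+i\theta)|$ for $y\ge\theta$. The integral is at most
$$CL^4V^{-1}(\delta/\theta)^2\ell_*\le CL^4\theta^\e\ell_*=o(\ell_*).$$
This is a contradiction.
\end{proof}

It remains to find enough pairs $(v,\rho)$ to try. Let $N(a,r)$ be the number of pairs with $\rho\le1$ dyadic, $v\in\rho^2\mathbb Z$ in the middle half of $I$, and $\ell(a,v,i\rho)\ge r$.

\begin{lemma}\label{l:count}
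For fixed $a$, almost surely $N(a,r)\ge r^{-d+\e}$ for all small $r$.
\end{lemma}

\begin{proof}
Let $t$ be in the middle third of $I$, and let $n\ge0$ be the largest integer with $\ell_n(a,t_n)\ge r$. It exists because $\ell_0(a,0)=1$ and $\ell_j\le C2^{-cj}$. By \eqref{e:grid} and distortion,
$$|\eta^a(t)-f^a_{t_{n+1}}(i2^{-n-1})|\le C\sum_{j>n}j^C\min(r,2^{-cj})\le Cr\log^C(1/r).$$
Each pair $(n,t_n)$ gives at most four values of $t_{n+1}$. So the image of the middle third is covered by $4N(a,r)+O(1)$ discs of this radius. This image has dimension $d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sharp}]
Let $\sigma=(q-\chi)/d+C_2\e$, with $C_2$ chosen below. Let $\mathcal A(v,\rho)$ be the set of $a$ in the support of $\nu$ with $\ell(a,v,i\rho)\ge\theta^\sigma$. It is determined by $B|_{[0,v]}$. For small $\e$, $\sigma$ stays below $\bu$ in the uniform case and below $\bp$ in the pointwise case, by a margin independent of $\e$. So by Proposition \ref{p:main}, for small $\theta$ and dyadic $\rho\le1$,
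$$a\in\mathcal A(v,\rho)\quad\text{implies}\quad K(a,v,i\rho)\le1/\theta\ \text{ and }\ \rho\ge\theta^C.$$

Call $(v,\rho)$ a \emph{trial} if $\rho\in[\theta^C,1]$ is dyadic, $v\in\rho^2\mathbb Z$ is in the middle half of $I$, and the block lies in $I$. The last condition excludes only $O(\theta^{-11\e})$ pairs. A trial is \emph{won} if it succeeds at some $a\in\mathcal A(v,\rho)$. By \eqref{e:success}, its conditional probability of being won, given $B|_{[0,v]}$, is at least
$$\pi(v,\rho)=\nu(\mathcal A(v,\rho))\,\theta^{q-\chi+C\e}.$$
By Fubini's theorem, almost surely the conclusion of Lemma \ref{l:count} holds for $\nu$-almost every $a$. Hence almost surely, for all small $\theta$,
$$\sum_{\text{trials}}\pi(v,\rho)\ge\theta^{q-\chi+C\e}\Big(\frac12\theta^{-\sigma(d-\e)}-C\theta^{-11\e}\Big)\ge\theta^{-13\e},$$
provided $C_2$ is large and $\e$ is small.

The trials split into at most $\theta^{-12\e}$ deterministic families, each with disjoint blocks. In some family the sum of $\pi$ is at least $\theta^{-\e}$. Along a fixed family, taken in order of time, the process
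$$\mathbf 1_{\{\text{no trial won so far}\}}\exp\Big(\sum_{\text{trials so far}}\pi\Big)$$
is a supermartingale. So the probability that some family has sum at least $\theta^{-\e}$ and wins no trial is at most $\theta^{-12\e}\exp(-\theta^{-\e})$. By Borel--Cantelli, almost surely some trial is won for every small $\theta$. Lemma \ref{l:loss} applies to it. Its exponent $\sigma+1-s+2\e$ is within $C\e$ of \eqref{e:target}, and so is less than $\beta$ for suitable $s$ and $\e$.
\end{proof}

\begin{proof}[End of the proofs of Theorems \ref{t:uniform}, \ref{t:pointwise} and \ref{t:times}]
The second assertion of Proposition \ref{p:sharp}, for all $k$ and rational $\beta$, completes Theorem \ref{t:pointwise}.

Apply the first assertion to all rational choices of the data. Let $J'\subset(1/2,\infty)$ be a compact interval with rational endpoints, and let $\beta>\min_{J'}\bu$ be rational and noninteger. By Taylor's theorem, the norm of $a\mapsto\eta^a(t)$ in $C^\beta(J')$ is unbounded on every interval of times $t$. This completes Theorem \ref{t:uniform}.

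This norm is lower semicontinuous in $t$, since $\eta^a(t)$ is jointly continuous. So the set where it exceeds a given number is open and dense. By Baire's theorem, it is infinite for all $J'$ and $\beta$ on a dense $G_\delta$ set of times. This is Theorem \ref{t:times}(ii).
\end{proof}

\section{Examples}\label{s:examples}

Here are some values of the two exponents, with $\bu$ rounded.
\begin{center}
\begin{tabular}{c|ccccc}
$\kappa$&$1$&$2$&$8/3$&$3$&$\uparrow4$\\\hline
$\bu$&$5.585$&$1.675$&$0.777$&$0.498$&$0$\\
$\bp$&$56/9$&$12/5$&$3/2$&$40/33$&$2/3$
\end{tabular}
\end{center}

\subsection{Example 1: derivatives on an interval}
We have $\bu=2$ at $\kappa\approx1.84$ and $\bu=1$ at $\kappa\approx2.46$. So near $\kappa=2$ the curve is a $C^1$ function of $\kappa$, but not a $C^2$ function. Between the second threshold and $4$ it is Lipschitz on no interval. No single H\"older exponent works for all $\kappa<4$.

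\subsection{Example 2: derivatives at a point}
We have $\bp=1$ at $\kappa=8(\sqrt2-1)\approx3.31$. The derivative $\partial_\kappa\gamma^\kappa$ almost surely exists in $C[0,1]$ at each fixed $\kappa$ below this value, and almost surely fails to exist at each fixed $\kappa$ between this value and $4$. Thus at $\kappa=8/3$ and $\kappa=3$ the curve is differentiable in $\kappa$, although it is Lipschitz in no neighborhood.

\end{document}
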